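# On Borel summation and renormalons for the integral equations of the Bethe ansatz

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The ground states of the Lieb–Liniger and Gaudin–Yang gases, and of several asymptotically free field theories in two dimensions, are described by a linear integral equation on an interval $[-B,B]$. Weak coupling corresponds to large $B$. Formal calculations and precise numerics have led to the conjecture that the perturbation series of these models are resurgent, and that the exact energy is the Borel sum of a transseries. We prove this conjecture.

The perturbation series are Borel summable in every nonreal direction, and their Borel transforms continue along all paths that avoid a lattice. The summed transseries converge at weak coupling and equal the exact solution.

In most of the models the perturbation series alone determines the energy. The Lieb–Liniger energy, for instance, is the median sum of its expansion in $\sqrt\gamma$. The energy of the repulsive Gaudin–Yang gas is an ordinary Borel sum.

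We also find the nearest Borel singularities. This gives the large-order behavior of the Lieb–Liniger series. It also establishes renormalons, at finite $N$, in the Bethe ansatz energies of the $O(N)$ sigma model, the principal chiral field and the Gross–Neveu model.

### 1.1 General setting

Let $\chi_r$ solve
$$\chi_r(\theta)-\int_{-B}^BK(\theta-\theta')\chi_r(\theta')\,d\theta'=r(\theta),\qquad|\theta|\le B,\tag{1.1}$$
where $r=\theta^{2j}$ or $r=\cosh\theta$. Put $I(r_1,r_2)=\int_{-B}^Br_2\chi_{r_1}\,d\theta$.

The first *assumption* concerns the symbol $t(\omega)=1-\int K(\theta)e^{i\omega\theta}d\theta$.

**(a1)** The symbol is a finite product $\prod_j(1-e^{-2\pi\ell_j|\omega|})^{\epsilon_j}$, with rational $\ell_j>0$, $\epsilon_j=\pm1$ and $d:=\sum\epsilon_j\in\{0,1\}$.

Since $t>0$ for $\omega\ne0$, equation (1.1) has a unique solution, which is smooth and even. Let $\Gamma^*(\kappa)=(2\pi)^{-1/2}e^\kappa\kappa^{1/2-\kappa}\Gamma(\kappa)$, and write
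$$g(\kappa)=\prod_j\Gamma^*(\ell_j\kappa)^{\epsilon_j}=\kappa^{-(d+a\kappa)/2}h(\kappa),\qquad a=2\sum_j\epsilon_j\ell_j .$$
The reflection formula gives $t(\omega)g(i\omega)g(-i\omega)=1$. Also $g\to1$ at infinity in $|\arg\kappa|\le3\pi/4$. The function $h$ is meromorphic in $\mathbb C$, with $h(0)>0$, and its zeros and poles are negative rationals. Fix $\tau>0$ so that $\tau\mathbb Z$ contains these points and $1$. Set
$$\vartheta(\kappa)=\frac\pi2(d-a\kappa),\qquad A(\kappa)=\sin\vartheta(\kappa)\,\frac{h(-\kappa)}{h(\kappa)},\qquad c_0=h(0)\Big(\frac{\sqrt\pi}2\Big)^d .$$

**(a2)** The zeros and poles of $h$ are simple.

**(a3)** Whenever $r=\cosh\theta$ is used, $h$ has no pole in $[-1,0]$ and no zero in $(-1,0]$, and $A$ has a simple zero at $1$.

*Models.* In the table $u=e^{-\pi|\omega|}$, and $h$ is given up to a factor $Ce^{C'\kappa}$. All six models satisfy (a1) and (a2). The last three, the field theories, satisfy (a3).

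| Model | $t$ | $d$ | $a$ | $h$ |
|---|---|---|---|---|
| Lieb–Liniger [2] | $1-u^2$ | $1$ | $2$ | $\Gamma(1+\kappa)$ |
| Attractive Gaudin–Yang [3] | $1+u^2$ | $0$ | $2$ | $\Gamma(\frac12+\kappa)$ |
| Repulsive Gaudin–Yang [3] | $\frac1{1+u^2}$ | $0$ | $-2$ | $1/\Gamma(\frac12+\kappa)$ |
| $O(N)$ sigma model [4], $N\ge3$, $\Delta=\frac1{N-2}$ | $\frac{1-u^{2\Delta}}{1+u}$ | $1$ | $2\Delta-1$ | $\frac{\Gamma(1+\Delta\kappa)}{\Gamma((1+\kappa)/2)}$ |
| $SU(N)$ principal chiral field [5], $N\ge2$, $\Delta=\frac1N$ | $\frac{(1-u^{2\Delta})(1-u^{2-2\Delta})}{1-u^2}$ | $1$ | $0$ | $\frac{\Gamma(1+\Delta\kappa)\Gamma(1+(1-\Delta)\kappa)}{\Gamma(1+\kappa)}$ |
| Gross–Neveu [6], $N\ge5$, $\Delta=\frac1{N-2}$ | $\frac{1+u^{1-2\Delta}}{1+u}$ | $0$ | $-2\Delta$ | $\frac{\Gamma((1+(1-2\Delta)\kappa)/2)}{\Gamma((1+\kappa)/2)}$ |

*Observables.* The parameter $B$ is auxiliary, and we trade it for an inverse coupling $z$. For the gases, define $z$ and the observables $F_j$ by
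$$I(1,1)=\frac{c_0^2z^{1+d}}{1+d},\qquad F_j=\frac{I(1,\theta^{2j})}{z^{2j+1+d}}.\tag{1.2}$$
Let $\gamma$ be the usual dimensionless coupling. For Lieb–Liniger, $z=8\pi/\sqrt\gamma$ and the energy is $e(\gamma)=256\gamma F_1$. For the unpolarized Gaudin–Yang gas, $z=2\pi^2/|\gamma|$. Its energy is a multiple of $F_1$, apart from the binding energy of pairs in the attractive case.

In a field theory with mass gap $m$, the particle and energy densities are
$$\rho=\frac m{2\pi}I(1,\cosh),\qquad\mathcal E=\frac{m^2}{2\pi}I(\cosh,\cosh).$$
We take these Bethe ansatz formulas as definitions. Fix $L\in\mathbb R$, which is a choice of scale. The running coupling $2/z$ and the observable $F$ are defined by
$$e^{z-L}z^{d-a}=\Big(\frac{I(1,\cosh)}{c_0h(1)}\Big)^2,\qquad F=4c_0^2z^d\,\frac{I(\cosh,\cosh)-c_*B}{I(1,\cosh)^2},\tag{1.3}$$
where $c_*=h(1)h(-1)\cos\vartheta(1)$.

In the three field theories $c_*=0$, so that $F$ is a multiple of $z^d\mathcal E/\rho^2$, with one exception: for $O(3)$, $c_*=\frac12$. To cover $\mathcal E$ in that case too, we count $2B-z+a\log z$ among the observables.

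#### 1.1.1 Notes on Borel summation

Let
$$\Sigma^+=\{-\tfrac{3\pi}2<\arg z<\tfrac\pi2\},\qquad\Sigma^-=\{-\tfrac\pi2<\arg z<\tfrac{3\pi}2\}.$$
A statement holds *in a sector* if it holds for large $|z|$ in each closed subsector. A *summable pair* consists of bounded holomorphic functions $y^\pm$ in $\Sigma^\pm$ whose difference is exponentially small in the right and in the left half-plane.

By the theorems of Ramis–Sibuya and Watson [17], such a pair has a common asymptotic series $\tilde y=\sum y_kz^{-k}$. Its Borel transform $\hat y(p)=\sum_{k\ge1}y_kp^{k-1}/(k-1)!$ converges near $0$. It continues to both half-planes $\pm\operatorname{Im}p>0$, with at most exponential growth in closed subsectors, and
$$y^\pm(z)=S^\pm\tilde y(z):=y_0+\int_0^{\infty e^{\pm i\phi}}e^{-pz}\hat y(p)\,dp,\qquad0<\phi<\pi .$$
For large fixed $R$, the Cauchy–Heine formula [17] reads
$$y_k=\frac1{2\pi i}\int_R^\infty\Big[(y^+-y^-)(z)+(-1)^k(y^--y^+)(-z)\Big]z^{k-1}dz+O(R^k).\tag{1.4}$$

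Let $\mathcal R$ be the set of series of summable pairs that are also *resurgent*: $\hat y$ continues along every path that starts near $0$ and avoids $\tau\mathbb Z$.

The set $\mathcal R$ is an algebra, stable under differentiation and under substitution into convergent power series. The formal maps $z+\tilde y(z)$ with $\tilde y\in\mathcal R$ form a group under composition. For summable pairs these facts follow from Cauchy's estimates. For resurgent series they are theorems of Sauzin [18], valid for any closed discrete singular set that contains $0$ and is stable under addition.

#### 1.1.2 Earlier work

The Lieb–Liniger equation is also Love's equation for the circular plate capacitor. Hutson [7] proved Kirchhoff's two-term formula, which in our units is
$$I(1,1)=\tfrac14B^2+\tfrac12B(\log8B-1)+o(B).\tag{1.5}$$
See [8] for further terms. Volin [9] found an algorithm that generates the series to high order. With it, factorial growth and the renormalons anticipated by 't Hooft [19] were observed numerically in [9–12]. Exactness of the median sum for $O(4)$ was proposed in [12]. Numerical evidence for Borel summability of the repulsive Gaudin–Yang energy is given in [16, §7.3.4].

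The closest work is that of Mariño, Miravitllas and Reis [13] and of Bajnok, Balog, Hegedűs and Vona [14, 15]. They derive the transseries from the Wiener–Hopf equation by separating poles from a cut. The variable (2.1), the expansion in chains of residues and the resulting predictions for the Stokes constants are due to them. In those papers the identification of the contour integrals with Borel sums, and the convergence of the transseries, rest on formal arguments and numerical checks. We know of no earlier proof of summability or resurgence for these models.

Our plan comes from Costin's treatment of nonlinear differential systems [1]. One solution is written as a convergent transseries both above and below a Stokes line. Comparing the two expressions gives resurgence relations, and these give the continuation of the Borel transforms. The real summation lies halfway across the Stokes jump. Here a Hankel equation takes the place of the differential system.

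### 1.2 Further notations and conventions

Put $\xi(z)=(z^ae^{-z})^\tau$. A *summable transseries* is an expression
$$\tilde Y=\sum_{l\ge0}\xi^l\tilde y_l,\qquad\tilde y_l\in\mathcal R,\qquad|S^\pm\tilde y_l|\le C^{l+1}\ \text{ in }\Sigma^\pm .$$
Here $C$ and the lower bound on $|z|$ depend on the subsector but not on $l$. With $\xi$ regarded as an independent variable, $\sum\xi^lS^\pm\tilde y_l$ is bounded and holomorphic for small $\xi$. Setting $\xi=\xi(z)$ defines $S^\pm\tilde Y$ in the right half-plane. Looking at the first nonzero $\tilde y_l$ shows that $S^+$ and $S^-$ are injective.

A *Stokes family* is a family $\tilde Y_s$, $s\in\mathbb C$, of summable transseries whose coefficients are polynomials in $s$ and which satisfy
$$S^-\tilde Y_s=S^+\tilde Y_{s+1}.\tag{1.6}$$
It is determined by $\tilde Y_0$, because (1.6) determines $\tilde Y_1,\tilde Y_2,\dots$ in turn. If $\tilde Y_0$ is a single power series $\tilde y$, then $S^+\tilde Y_{1/2}=S^-\tilde Y_{-1/2}$ is Écalle's *median sum* of $\tilde y$ [20]. It depends on $\tilde y$ alone.

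### 1.3 Main results

Assume (a1)–(a3), and let $F$ be any of the observables above.

(a) *Analytic structure.*

**Theorem 1.** *As $z\to+\infty$, $F$ has an asymptotic power series $\tilde F$ in $1/z$, and $\tilde F\in\mathcal R$.*

(b) *Connection with (1.1); Stokes phenomenon.*

**Theorem 2.** *There is a Stokes family $\tilde Y_s=\tilde F+\sum_{l\ge1}\xi^l\tilde y_l(s)$ such that, for all large $z>0$,*
$$F(z)=S^+\tilde Y_{1/2}(z)=S^-\tilde Y_{-1/2}(z).$$
*Both sums converge geometrically.*

(c) *Recovery from perturbation theory.*

**Theorem 3.** *(i) For the Lieb–Liniger gas, the attractive Gaudin–Yang gas and the principal chiral field, $F$ is the median sum of $\tilde F$.*

*(ii) The same holds for the $O(N)$ model with $N\ge4$, once $\mathcal E$ is replaced by $\mathcal E+\frac{m^2}8\cot\pi\Delta$.*

*(iii) For the repulsive Gaudin–Yang gas, $\tilde F$ is Borel summable along $\mathbb R_+$, and its sum is $F$.*

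(d) *Large orders and renormalons.*

**Theorem 4.** *(i) The Lieb–Liniger series $e(\gamma)\sim\gamma\sum_ke_k\gamma^{k/2}$ satisfies*
$$e_k=-\frac{512}{\pi e^4}\,\frac{\Gamma(k)}{(8\pi)^k}\,(1+o(1)).$$

*(ii) For the observable (1.3), the coefficient of $z^{-k}$ in $\tilde F$ is*
$$\Gamma(k+a)\big(C_++o(1)\big)+(-1)^k\Gamma(k-a)\big(C_-+o(1)\big),$$
*where*
$$C_+=-\frac{2e^L}\pi A'(1)\ne0,\qquad C_-=\frac{e^{-L}}{2\pi}\operatorname*{Res}_{\kappa=-1}A .$$
*The Borel transform is singular at $p=1$. It is singular at $p=-1$ if $C_-\ne0$.*

The points $p=1$ and $p=-1$ are the leading infrared and ultraviolet renormalons. The table shows that $C_-\neq0$ in all the field theories except $O(3)$.

## 2 Proofs and further results

Wiener–Hopf factorization turns (1.1) into a Hankel equation on the imaginary axis. That contour can be folded onto a ray above or below the positive axis, at the cost of a sum of residues. The equation on a ray alone makes sense in a sector of opening $2\pi$ in the coupling, and supplies the lateral sums. The residues supply the exponentials.

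We first study the equation on a ray and the effect of adding residues. We then compare the two rays, and finally return to (1.1).

Throughout, $w$ is large, $\kappa=x/w$, and for $\operatorname{Re}w>0$
$$2B=w-a\log w .\tag{2.1}$$
Until §2.2.3, series and transseries are in the variable $w$. With principal powers, put
$$G(x)=e^{x/2}x^{-(d+a\kappa)/2}h(\kappa),\qquad E(x)=e^{-x}x^{a\kappa}\frac{h(-\kappa)}{h(\kappa)} .$$
For $w>0$ we have $G(x)=w^{-d/2}e^{\kappa B}g(\kappa)$, and $G(-x)/G(x)=e^{\pm i\vartheta(\kappa)}E(x)$ when $\pm\operatorname{Im}x>0$.

### 2.1 Technical constructions and results

#### 2.1.1 The equation on a ray

At a fixed distance from $\tau\mathbb Z\setminus\{0\}$, Stirling's formula and the reflection formula give
$$\big|\,|\kappa|^{a\kappa}h(-\kappa)/h(\kappa)\big|\le Ce^{C|\kappa|}.\tag{2.2}$$
For such $\kappa$, for $|\arg x|\le\frac\pi2-\delta$ and for large $w$, it follows that
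$$|e^{\pm i\vartheta}E(x)|\le C\exp\Big(-\operatorname{Re}x+C|x|\frac{\log|w|}{|w|}\Big)\le Ce^{-c|x|}.\tag{2.3}$$

For $w\in\Sigma^\pm$, let $\Gamma^\pm$ be the segment $[0,3]$ followed by the ray from $3$ in the direction $\frac12\arg w\pm\frac\pi4$. On a closed subsector this direction stays away from $\pm\frac\pi2$, and $\Gamma^\pm/w$ stays away from $\tau\mathbb Z\setminus\{0\}$. Hence (2.3) holds on $\Gamma^\pm$. Define
$$\mu^\pm(q)=\frac1\pi\int_{\Gamma^\pm}\sin\vartheta(\kappa)\,E(x)q(x)\,dx .$$

Let $\mathcal X$ be the Banach space of functions that are measurable on $(0,3]$ and holomorphic in $\operatorname{Re}x>3$, with norm $\sup|x|^{1/4}|q(x)|$.

We use *sources* of two kinds. The first is
$$\varphi_j(x)=\int\frac{d\Lambda_j(y)}{y-x},\qquad d\Lambda_j=\frac{(2j)!}{2\pi i}\,\frac{G(y)\,dy}{y^{2j+1}},$$
where $y$ runs over the circle of radius $1$ or $2$, with $|\arg y|<\pi$. This function is bounded on both sides of the point where the circle meets $\mathbb R_+$. It is a convergent power series in $1/w$ with values in $\mathcal X$, and it is $O(1/x)$ at infinity. The second kind is
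$$\psi_n(x)=\frac1{n-x/w},\qquad n\in\mathcal Z:=\{n\in\tau\mathbb Z\setminus\{0\}:A(n)=0\}.$$

For a linear functional $\mu$, let $M_\mu q(x)=\mu\big(q(\cdot)/(\,\cdot+x)\big)$. Given a source $f$, let $q_f\in f+\mathcal X$ solve $(1+M_\mu)q_f=f$. Define the *bracket*
$$[f_1,f_2]_\mu=\mu(f_2\,q_{f_1}).$$
We write $M^\pm$ and $[\,\cdot,\cdot\,]^\pm$ when $\mu=\mu^\pm$.

**Lemma 5.** *In $\Sigma^\pm$ the operator $1+M^\pm$ has a uniformly bounded inverse on $\mathcal X$. The brackets $[f_1,f_2]^\pm$ are symmetric, holomorphic in $w$, and bounded uniformly in the indices $n\in\mathcal Z$.*

*Proof.* For $u\in\Gamma^\pm$ and $\operatorname{Re}x\ge0$ we have $|u+x|\ge c(|u|+|x|)$. Also $\sin\vartheta\,E\to d\,e^{-x}$ uniformly on bounded sets as $w\to\infty$. By (2.3) and a deformation of the contour, $M^\pm$ tends in norm to $\mathcal C\circ(d\,e^{-x})$, where
$$\mathcal Cq(x)=\frac1\pi\int_0^\infty\frac{q(u)\,du}{u+x}.$$

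Consider this limit first on $x^{-1/4}L^\infty(\mathbb R_+)$. The operator $\mathcal C$ is a Mellin convolution that multiplies $x^{-\beta}$ by $1/\sin\pi\beta$. The Mellin convolution
$$\mathcal Dq(x)=\frac2{\pi^2}\int_0^\infty\frac{\sqrt{xu}\,\log(x/u)}{x^2-u^2}\,q(u)\,du$$
multiplies $x^{-\beta}$ by $1/(1+\sin\pi\beta)$. Thus $(1+\mathcal C)^{-1}=1-\mathcal D$. The kernel of $\mathcal D$ is positive, so its norm is $1/(1+\sin\frac\pi4)<1$. Therefore
$$1+\mathcal C\circ(d\,e^{-x})=(1+\mathcal C)\big(1-\mathcal D\circ(1-d\,e^{-x})\big)$$
is invertible.

If $f\in\mathcal X$, the solution on $\mathbb R_+$ extends to an element of $\mathcal X$ by the formula $q=f-\mathcal C(d\,e^{-x}q)$. So the limit operator is invertible on $\mathcal X$, and so is $1+M^\pm$ for large $w$.

The $\psi_n$ are uniformly bounded on $\Gamma^\pm$, and $q_f=f-(1+M^\pm)^{-1}M^\pm f$. This gives the bounds. Symmetry follows from Fubini's theorem, since $(ux)^{-1/4}(u+x)^{-1}$ is integrable at the origin. Holomorphy follows by keeping the contour locally fixed. ∎

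#### 2.1.2 Adding residues

Let $w$ lie in the right or the left half-plane, and let $n$ range over the points of $\tau\mathbb Z$ with $n\operatorname{Re}w>0$. In the left half-plane, $\xi$ stands for $((-w)^{-a}e^w)^\tau$. Define
$$\nu_{s,\lambda}(q)=\sum_n\operatorname*{Res}_{x=nw}\,b(\kappa)E(x)q(x),\qquad b=2is\sin\vartheta-\lambda\cos\vartheta .$$
We use $\lambda=0$ with arbitrary sources. We use $\lambda=1$ only for $\operatorname{Re}w>0$, with the sources $\varphi_j$ and, under (a3), $\psi_1$.

**Lemma 6.** *Let $\sigma\in\{0,1,2\}$ be the number of sources of type $\varphi_j$ among $f_1,f_2$, and let $\nu=\nu_{s,\lambda}$. Then $1+M_{\mu^\pm+\nu}$ is invertible on $\mathcal X$, and*
$$[f_1,f_2]_{\mu^\pm+\nu}=[f_1,f_2]^\pm+w^{1-\sigma}\sum_{l\ge1}\xi^lc_l^\pm(w).\tag{2.4}$$
*Each $c_l^\pm$ is a polynomial in $s$ and in brackets $[\,\cdot,\cdot\,]^\pm$, the same for both signs, whose coefficients are convergent series in $1/w$. Moreover $|c_l^\pm|\le C^l$ in all of $\Sigma^\pm$.*

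*If $\lambda=1$ and $f_1=f_2=\psi_1$, the term $2c_*wBe^{-2B}/h(1)^2$ must be added to (2.4).*

*Proof.* We first locate the poles. By (a2), a pole of $bE$ at $nw$ is simple. It comes from a pole of $h(-\kappa)/h(\kappa)$ at $n$. This quotient then vanishes at $-n$, so $-n\in\mathcal Z$.

Multiplication by one source $\psi_{n'}$ creates no new pole, unless $\lambda=1$, $n'=1$ and $h(-1)\ne0$. In that case it creates a simple pole at $w$. Then $\sin\vartheta(1)=0$ by (a3). Since $\vartheta(1)+\vartheta(-1)=\pi d$, we get $-1\in\mathcal Z$. So all poles of $bE$ and of $bEf_i$ are simple and lie at points $nw$ with $-n\in\mathcal Z$.

The poles of $bEf_1f_2$ are simple too, except for a double pole at $w$ when $f_1=f_2=\psi_1$ in the case just described. There the derivative of the factor $e^{-2B\kappa}$ of $E$ gives the stated extra term.

Apart from that term, each of these residues has the form $w\xi^{|n|/\tau}$ times a convergent series in $1/w$. This series is bounded by $C^{|n|/\tau}$, by (2.2) and Cauchy's formula. Each factor $\varphi_j$ contributes a further $1/w$. In particular $M_\nu$ has exponentially small norm on $\mathcal X$, which gives invertibility.

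Now let $q_f$ refer to $\mu^\pm$, and let $q$ be the solution for $\mu^\pm+\nu$ with source $f_1$. Then $q=(1+M^\pm)^{-1}(f_1-M_\nu q)$. By symmetry,
$$\mu^\pm(f_2q)=[f_1,f_2]^\pm-\nu(q\,M^\pm q_{f_2}).$$
Adding $\nu(f_2q)$ and expanding $q$ in a Neumann series, we get
$$[f_1,f_2]_{\mu^\pm+\nu}=[f_1,f_2]^\pm+\sum_{k\ge0}(-1)^k\,\nu\Big(q_{f_2}\big((1+M^\pm)^{-1}M_\nu\big)^kq_{f_1}\Big).\tag{2.5}$$

The operator $(1+M^\pm)^{-1}M_\nu$ applies $\nu$ against the kernel $R(\cdot,y)=(1+M^\pm)^{-1}(\,\cdot+y)^{-1}$. Since $(x+nw)^{-1}=-\psi_{-n}(x)/w$, at the poles we have
$$(q_f-f)(nw)=\frac{[f,\psi_{-n}]^\pm}w,\qquad R(nw,n'w)=\frac1{(n+n')w}-\frac{[\psi_{-n},\psi_{-n'}]^\pm}{w^2}.\tag{2.6}$$
Here $n$ and $n'$ have the same sign.

The $k$th term of (2.5) is a sum over chains $n_0,\dots,n_k$, each with $k+1$ residues and $k$ factors $R$. Such a chain contributes $w^{1-\sigma}\xi^l$, where $l\tau=\sum|n_i|$, times a polynomial of the stated kind. By Lemma 5 this polynomial is bounded by $C^l$ in $\Sigma^\pm$. At most $2^l$ chains have a given $l$. ∎

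#### 2.1.3 A lemma on analytic structure

Let $y$ be holomorphic and of polynomial growth in $\Sigma^\pm$. For $\pm\operatorname{Im}p>0$ put
$$\mathcal B^\pm y(p)=\frac1{2\pi i}\int e^{pw}y(w)\,dw .$$
The contour lies in $\Sigma^\pm$ and crosses the direction $-\arg p$ counterclockwise. It begins and ends in directions where $\operatorname{Re}(pw)<0$. For a summable pair, $\mathcal B^\pm y^\pm$ are the continuations of $\hat y$ to the two half-planes.

The next lemma is a contour-integral version of the way [1] derives continuation from a decomposition of the jump.

**Lemma 7.** *Let $\Phi^\pm=\sum_{l=0}^ke^{-l\tau w}y_{l,\pm}$, where the $y_{l,\pm}$ are holomorphic and of polynomial growth in $\Sigma^\pm$. Suppose that $\Phi^+-\Phi^-=O(e^{-\beta\operatorname{Re}w})$ in the right half-plane, for every $\beta<(k+1)\tau$. Then the two functions $\sum_l\mathcal B^\pm y_{l,\pm}(p-l\tau)$ continue each other across $(k\tau,(k+1)\tau)$.*

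*Proof.* Take a large $w_0>0$ and consider
$$J(p)=\int_{w_0}^{\infty e^{3\pi i/4}}e^{pw}\Phi^-dw-\int_{w_0}^{\infty e^{-3\pi i/4}}e^{pw}\Phi^+dw+\int_{w_0}^{\infty}e^{pw}(\Phi^+-\Phi^-)\,dw .$$
The first two paths start along the circle $|w|=w_0$. The function $J$ is independent of $w_0$ and holomorphic near the interval.

Let $p$ lie slightly above the interval, and take $0<\delta<\arg p$. The first and third paths can be rotated to the direction $\frac\pi2-\delta$. The terms in $\Phi^-$ then cancel, leaving $2\pi i\sum_l\mathcal B^+y_{l,+}(p-l\tau)$. Below the interval, rotate the second and third paths to $-\frac\pi2+\delta$ instead. ∎

### 2.2 Main proofs

#### 2.2.1 Resurgence relations

The region between $\Gamma^+$ and $\Gamma^-$ contains the points $nw$ with $n\operatorname{Re}w>0$. Close it by arcs $|\kappa|=(l+\frac12)\tau$, on which (2.3) holds. The residue theorem gives
$$\mu^-=\mu^++\nu_{1,0}\quad(\operatorname{Re}w>0),\qquad\mu^+=\mu^-+\nu_{1,0}\quad(\operatorname{Re}w<0).\tag{2.7}$$

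**Proposition 8.** *Each pair $[f_1,f_2]^\pm$ is summable, and its series lies in $\mathcal R$.*

*Proof.* Summability follows from (2.7) and Lemmas 5 and 6.

Let $\mathcal F$ be the algebra of pairs generated by the brackets, by $w$, and by convergent series in $1/w$. Apply (2.7) and Lemma 6 with $s=\pm1$, $\lambda=0$. In either half-plane, each member of a pair in $\mathcal F$ then has an expansion in powers of $\xi$. The coefficients are members, of the opposite sign, of pairs in $\mathcal F$.

Let $\mathcal H^\pm$ be the linear span of the functions
$$\mathcal B^\pm(w^\alpha y^\pm)(p-n),\qquad y\in\mathcal F,\ \alpha\in\mathbb R,\ n\in\tau\mathbb Z,$$
on the half-plane $\pm\operatorname{Im}p>0$. Multiply the expansion of $y^\pm$ in the right half-plane by $w^\alpha$, and truncate it after $\xi^k$. By Lemma 7, $\mathcal B^\pm(w^\alpha y^\pm)$ continues across $(k\tau,(k+1)\tau)$ to an element of $\mathcal H^\mp$.

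The substitution $(w,p)\mapsto(-w,-p)$ gives the same conclusion for negative intervals, because different branches of a power differ by constant factors. By translation, every element of $\mathcal H^\pm$ continues across every component of $\mathbb R\setminus\tau\mathbb Z$ to an element of $\mathcal H^\mp$.

Up to homotopy, a path in $\mathbb C\setminus\tau\mathbb Z$ crosses the real axis finitely many times. Continuation along it is therefore possible. ∎

Consequently the sum $\sum_l\xi^lc_l^\pm$ in (2.4) is, in the right half-plane, the sum $S^\pm$ of a summable transseries.

#### 2.2.2 Connection with the integral equation

To each $r$ we attach a factor $N_r$, a measure $\Lambda_r$, and the source $f_r(x)=\int d\Lambda_r(y)/(y-x)$.

- For $r=\theta^{2j}$: $N_r=w^{2j+d/2}$, $\Lambda_r=\Lambda_j$ and $f_r=\varphi_j$.
- For $r=\cosh\theta$: $N_r=h(1)e^B/(2w)$, $\Lambda_r=w\delta_w$ and $f_r=\psi_1$.

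We use radius $1$ for $r_1$ and radius $2$ for $r_2$, and put
$$W_\mu(r_1,r_2)=\iint\frac{d\Lambda_{r_1}(y_1)\,d\Lambda_{r_2}(y_2)}{y_1+y_2}+[f_{r_1},f_{r_2}]_\mu .$$
The double integral is $w/2$ if $r_1=r_2=\cosh$. Otherwise it is a convergent series in $1/w$.

**Proposition 9.** *For large $w>0$,*
$$I(r_1,r_2)=2wN_{r_1}N_{r_2}W_\mu(r_1,r_2),\qquad\mu=\mu^++\nu_{1/2,1}.\tag{2.8}$$

*Proof.* Write $r=r_1$, extend $\chi_r$ by zero, and put
$$X(\kappa)=\int\chi_re^{\kappa\theta}d\theta,\qquad T(\kappa)=-\int_B^\infty(K*\chi_r)(\theta)\,e^{-\kappa(\theta-B)}d\theta .$$
By (a1), $K$ and $K'$ are $O(\theta^{-2})$. Hence, in $\operatorname{Re}\kappa\ge0$, we have $T=O(1/\kappa)$ at infinity and $T(\kappa)-T(0)=O(|\kappa|^{1/2})$.

For $r=\theta^{2j}$, let $P_0=-(2j)!\,e^{\kappa B}\kappa^{-2j-1}$, and let $P$ be its principal part at $0$. For $r=\cosh\theta$, let $P_0=0$ and
$$P=\frac{e^B}{2(1-\kappa)}-\frac{e^{-B}}{2(1+\kappa)} .$$
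The Fourier transform of $\chi_r-K*\chi_r$ gives, for $\kappa=i\omega$,
$$t(\omega)X(\kappa)=e^{\kappa B}(P+T)(-\kappa)+e^{-\kappa B}(P+T)(\kappa).\tag{2.9}$$
This identity is unchanged if $P$ is replaced by $P-P_0$. If $d=1$, then $t(0)=0$, and so $(P-P_0+T)(0)=0$. For either value of $d$, the product $g\,(P-P_0+T)$ is therefore bounded near $0$.

Define $Q(x)$ and $Q_0(x)$ by
$$g\,(P+T)=wN_rQ,\qquad gP_0=wN_rQ_0 .$$
Then $Q-Q_0$ is bounded near $0$, and $Q=O(1/x)$ at infinity. The function $Q$ is holomorphic in $\operatorname{Re}x>0$, except for a pole with principal part $\psi_1$ when $r=\cosh$. Multiplying (2.9) by $g(-\kappa)e^{-\kappa B}$ gives
$$Q(-x)=\frac{e^{-\kappa B}X(\kappa)}{wN_r\,g(\kappa)}-e^{\pm i\vartheta}E(x)Q(x),\qquad x\in\pm i\mathbb R_+ .\tag{2.10}$$

Use (2.10) to continue $Q(-x)$ into the right half-plane, with the upper sign above $\Gamma^+$ and the lower sign below it. Let $q=Q-Q_0$ inside the circle that carries $\Lambda_r$, and $q=Q$ elsewhere. For $r=\cosh$, simply take $q=Q$.

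Near $0$ we have $Q_0(-x)=-e^{\pm i\vartheta}EQ_0(x)$ for $\pm\operatorname{Im}x>0$. The function $q(-x)$ thus has the following properties.

- It is bounded near $0$.
- Its value above $\Gamma^+$ minus its value below is $-2i\sin\vartheta\,E\,q$.
- At the points $nw$, $n>0$, it has the principal parts of $-e^{-i\vartheta}Eq$.
- It tends to $0$ on the circles $|\kappa|=(l+\frac12)\tau$.

For the last property, the first term in (2.10) is $O(1/\kappa)$. The factor $e^{\pm i\vartheta}E$ is bounded by (2.3) for $|\arg x|\le\frac\pi4$. In the rest of the right half-plane it is bounded because $g(\pm\kappa)\to1$.

Now apply Cauchy's formula. The jump across the circle, or the pole at $-w$, contributes the source. Since $-e^{-i\vartheta}=i\sin\vartheta-\cos\vartheta$, the result is
$$q=f_r-M_\mu q\tag{2.11}$$
away from $-\Gamma^+$ and the poles. As $q-f_r\in\mathcal X$, this $q$ is the solution $q_{f_r}$ for $\mu$.

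It remains to compute $I$. For small nonreal $\kappa$, (2.10) says that
$$X=w^{1+d/2}N_r\big(G(x)Q(-x)+G(-x)Q(x)\big).$$
If $r_2=\theta^{2j}$, Cauchy's formula on $|x|=2$ gives
$$I=X^{(2j)}(0)=2wN_rN_{r_2}\int q(-y)\,d\Lambda_{r_2}(y).$$
Insert (2.11). The circle meets $\Gamma^+$ transversally, so Fubini's theorem applies and gives (2.8).

If $r_2=\cosh$, then $I=X(1)$. For $y$ near $w$, formulas (2.10) and (2.11) give
$$\frac{e^{-\kappa B}X(\kappa)}{wN_r\,g(\kappa)}\bigg|_{\kappa=y/w}=f_r(-y)+\mu\Big(\frac{q(\cdot)}{y-\cdot}\Big),$$
provided the residue at $y$ is included in $\mu$. Write the residues near $w$ as an integral over a fixed small circle, and let $y\to w$. This gives (2.8). ∎

#### 2.2.3 Proof of Theorems 1 and 2

Replace $\mu$ in (2.8) by $\mu^\pm+\nu_{s,\lambda}$. The extra term in Lemma 6 contributes exactly $\lambda c_*B$ to $I(\cosh,\cosh)$, and we drop it, as in (1.3).

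By Lemma 6 and Proposition 8, the quantities $W(1,\theta^{2j})$, $W(1,\cosh)$ and $2W(\cosh,\cosh)/w$ are sums of summable transseries. By (2.7) they form Stokes families. The last one tends to $1$. The Appendix shows that
$$W(1,1)\to\frac{c_0^2}{2(1+d)},\qquad W(1,\cosh)\to c_0 .\tag{2.12}$$

Put $\eta=z-w$. For the gases, (1.2) becomes
$$\eta=w\Big[\big(2(1+d)c_0^{-2}\,W(1,1)\big)^{1/(1+d)}-1\Big].$$
Since $\sigma=2$ in (2.4), the expression in square brackets is $1/w$ times a summable transseries. For the field theories, (1.3) becomes
$$\eta+(d-a)\log\Big(1+\frac\eta w\Big)=L+2\log\frac{W(1,\cosh)}{c_0},$$
which is solved by the analytic implicit function theorem. In both cases $\eta=H^\pm(w,\xi)$ for a summable transseries $H$. Let $\eta_\infty$ be its constant term.

The observables are
$$F_j=2\Big(\frac wz\Big)^{2j+1+d}W(1,\theta^{2j}),\qquad F=\Big(\frac zw\Big)^d\,\frac{2c_0^2\,W(\cosh,\cosh)}{w\,W(1,\cosh)^2},\tag{2.13}$$
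and $2B-z+a\log z=-\eta+a\log(z/w)$. All of them are therefore summable transseries in $w$.

To pass to the variable $z$, treat $\zeta=\xi(z)$ as independent. We must solve
$$\eta=H^\pm\big(z-\eta,\ \zeta e^{\tau\eta}(1-\eta/z)^{a\tau}\big).\tag{2.14}$$
For large $z$ in $\Sigma^\pm$ and small $\zeta$, the right side maps the disc $|\eta-\eta_\infty|\le1$ into the concentric disc of radius $\frac12$. By Rouché's theorem there is a unique fixed point, holomorphic in $(z,\zeta)$. The observables become bounded holomorphic functions of $(z,\zeta)$, so their Taylor coefficients in $\zeta$ are bounded by $C^{l+1}$.

At $\zeta=0$, the function $w_0=z-\eta_0(z)$ is the inverse of $w+H_0(w)$, where $H=\sum\xi^lH_l$. So the series of $\eta_0$ lies in $\mathcal R$, and it does not depend on $s$ or $\lambda$.

Implicit differentiation gives each higher coefficient of $\eta$ as a polynomial in $1/z$, $e^{\tau\eta_0}$, $(1+H_0'(w_0))^{-1}$, powers of $w_0/z$, and the $H_l$ and their derivatives at $w_0$. By §1.1.1 these coefficients, and hence those of the observables, lie in $\mathcal R$. They are polynomials in $s$.

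When $\zeta=\xi(z)$, the equations (2.14) for $(-,s)$ and for $(+,s+1)$ coincide. Uniqueness of the fixed point gives (1.6). For $(+,\frac12)$ and $\lambda=1$, Proposition 9 shows that the true value of $z-w$ is the fixed point. This proves Theorem 2, and Theorem 1 follows. ∎

#### 2.2.4 Proof of Theorem 3

For $\lambda=0$ the Stokes family just constructed has $\tilde Y_0=\tilde F$, since $\nu_{0,0}=0$. It therefore gives the median sum. We only need to compare $\lambda=1$ with $\lambda=0$.

In the models of (i) and (ii), $\cos\vartheta$ vanishes at every pole $n$ of $h(-\kappa)$:

- Lieb–Liniger: $n$ is an integer, and $\vartheta=\frac\pi2-\pi n$.
- Attractive Gaudin–Yang: $n\in\frac12+\mathbb Z$, and $\vartheta=-\pi n$.
- Principal chiral field: $\vartheta\equiv\frac\pi2$.
- $O(N)$: $n$ is even, $\Delta n$ is an integer, and $\vartheta=\frac\pi2(1+n-2\Delta n)$.

In the field theories of (i) and (ii), $h(-1)=0$. So $\lambda$ enters only through the residue of $bE\psi_1^2$ at $w$. That residue adds the constant $\frac12h(1)h'(-1)\cos\vartheta(1)$ to $I(\cosh,\cosh)$.

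For the principal chiral field this constant is zero. For $O(N)$ we have $\vartheta(1)=\pi(1-\Delta)$ and
$$h(\kappa)h(-\kappa)=\frac{\kappa\cos(\pi\kappa/2)}{\sin\pi\Delta\kappa},$$
so the constant is $-\frac\pi4\cot\pi\Delta$. This proves (i) and (ii).

In (iii), $h$ has no poles, so no residues occur in the right half-plane. There $S^+\tilde F=S^-\tilde F=F$. This function has Gevrey-1 asymptotics in $|\arg z|<\frac{3\pi}2$, and Watson's theorem applies in the direction $\mathbb R_+$. ∎

#### 2.2.5 Proof of Theorem 4

We compute the leading jumps of $F^\pm=S^\pm\tilde F$ and use (1.4). By (2.5), a single pole at $nw$, with residue $m_n$ of $bE$, changes $W(r_1,r_2)$ to first order by
$$\delta W=m_n\,q_{f_{r_1}}(nw)\,q_{f_{r_2}}(nw).\tag{2.15}$$

*Part (ii).* Here $z=w+L+o(1)$. By (a3), the leading jump on the positive axis is the residue of $2i\sin\vartheta\,E\psi_1^2$ at $w$. It affects only $W(\cosh,\cosh)$, and equals $2iA'(1)w^{1+a}e^{-w}$. By (2.13),
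$$F^--F^+=4iA'(1)e^Lz^ae^{-z}(1+o(1)),\qquad z\to+\infty .$$

On the negative axis the first possible pole is $n=-1$, with
$$m_{-1}=2iw\,e^w(-w)^{-a}\operatorname*{Res}_{\kappa=-1}A .$$
By (2.6), $q_{f_r}(-w)=W(r,\cosh)/w$. Hence (2.15) gives
$$\delta\log\frac{W(\cosh,\cosh)}{W(1,\cosh)^2}=-\frac{m_{-1}W(\cosh,\cosh)}{w^2}=-\frac{m_{-1}}{2w}(1+o(1)).$$
At fixed $z$ the value of $w$ also jumps, by $O(m_{-1}/w)$. This is negligible, since $\partial F/\partial w=O(1/w)$ in (2.13). Thus
$$F^--F^+=ie^{-L}e^z(-z)^{-a}\Big(\operatorname*{Res}_{\kappa=-1}A+o(1)\Big),\qquad z\to-\infty .$$

Formula (1.4) gives the coefficients, and shows that the Borel transform is holomorphic in the unit disc. If it were regular at $1$ or at $-1$, the corresponding jump would be $O(e^{-(1+\varepsilon)|z|})$. This proves (ii).

*Part (i).* Now $c_0^2=\frac18$ and
$$A(\kappa)=\cos(\pi\kappa)\,e^{-2\kappa}\,\frac{\Gamma(1-\kappa)}{\Gamma(1+\kappa)} .$$
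There is no jump on the negative axis. On the positive axis the first residue is $m_1=2ie^{-2}w^3e^{-w}$.

Write $I_0=I(1,1)$, $I_2=I(1,\theta^2)$ and $q_j=q_{\varphi_j}$. We have $e(\gamma)/\gamma=I_2/I_0^2$, and fixing $z$ means fixing $I_0$. Up to smaller exponentials, the jump of $e/\gamma$ is therefore
$$I_0^{-2}\Big(\delta I_2-\frac{dI_2}{dI_0}\,\delta I_0\Big).$$
By (2.16) and (2.17) below, $dI_2/dI_0=w^2\alpha_1/\alpha_0$ up to an exponentially small error. Then (2.15) and (2.19) give
$$\delta I_2-\frac{dI_2}{dI_0}\delta I_0\sim2w^4m_1\,q_0(w)\Big(q_1(w)-\frac{\alpha_1}{\alpha_0}q_0(w)\Big)\sim c_0^2\,w\,m_1 .$$

Since $I_0\sim w^2/16$, the jump of $e/\gamma$ is asymptotic to $64ie^{-2}e^{-w}$. Formula (1.5) gives $z=w+\log16-2+o(1)$. So the lower sum minus the upper sum is $1024\,i\,e^{-4}e^{-z}(1+o(1))$. Insert this in (1.4) and use $z=8\pi/\sqrt\gamma$. ∎

### 2.3 Appendix: boundary values and the limit $w=\infty$

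Differentiating (1.1) in $B$ and using the symmetry of $K$ gives the standard identity
$$\frac{d}{dB}I(r_1,r_2)=2\chi_{r_1}(B)\chi_{r_2}(B).\tag{2.16}$$
Let $x\to\infty$ along $\arg x=-\frac\pi4$ in (2.10) and (2.11), which hold for either radius. Since $\kappa e^{-\kappa B}X(\kappa)\to\chi_r(B)$, we obtain
$$\chi_{\theta^{2j}}(B)=w^{2j+d/2}\alpha_j,\qquad\alpha_j=\int d\Lambda_j+\mu(q_j),\tag{2.17}$$
where $q_j=q_{\varphi_j}$. Replacing $\mu$ by $\mu^\pm$ changes $\alpha_j$ by an exponentially small amount. For $\mu^\pm$, expanding the Cauchy kernel gives
$$q_j(x)=-\frac{\alpha_j}x+\frac{\beta_j}{x^2}+O(x^{-3}),\qquad x\to+\infty,\tag{2.18}$$
uniformly in $w$. By the proof of Lemma 5, $\alpha_j$ and $\beta_j$ converge to their values for the limit equation at $w=\infty$.

If $d=0$, the limit of $M^\pm$ is zero, and $q_0=-h(0)/x$ outside the circle.

If $d=1$, consider the following functions, where $K_1,K_2$ are modified Bessel functions:
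$$Q^{(0)}=-\frac{h(0)}2x^{-1/2}e^{x/2}K_1\Big(\frac x2\Big),\qquad Q^{(1)}=\frac{Q^{(0)}}8-\frac{h(0)}4x^{-3/2}e^{x/2}K_2\Big(\frac x2\Big).$$
They are $O(1/x)$ at infinity in $|\arg x|\le\pi$. Near $0$, $Q^{(j)}$ differs from $-(2j)!\,h(0)e^{x/2}x^{-2j-3/2}$ by a bounded function. The connection formula for $K_1$ and $K_2$ gives
$$Q^{(j)}(e^{-i\pi}x)-Q^{(j)}(e^{i\pi}x)=-2ie^{-x}Q^{(j)}(x),\qquad x>0 .$$
The argument that led to (2.11) now shows that the solution $q_j$ of the limit equation equals $Q^{(j)}$ outside the circle.

For both values of $d$ we conclude that $\alpha_0\to c_0$. The first limit in (2.12) follows by integrating (2.16). The second follows from
$$W(1,\cosh)=\int\frac{w\,d\Lambda_0(y)}{w+y}+\mu(\psi_1q_0)=\alpha_0+o(1).$$

Finally, for $d=1$ we have $Q^{(1)}-Q^{(0)}/8\sim-c_0/(2x^2)$. Hence $\alpha_1/\alpha_0\to\frac18$ and $\beta_1-\beta_0/8\to-c_0/2$. By (2.18),
$$q_0(w)\sim-\frac{c_0}w,\qquad q_1(w)-\frac{\alpha_1}{\alpha_0}q_0(w)\sim-\frac{c_0}{2w^2}.\tag{2.19}$$
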